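\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title{Stability of Smooth Subvarieties of Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{example}[1][Example]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\begin{abstract}
We extend Mumford's theorem on the stability of smooth hypersurfaces to higher codimension. If $r\leq 2n$, then every smooth $n$-fold in $\PP^{r}$ which lies on no hypersurface of small degree is Chow stable and Hilbert stable. For $n\geq 2$ this fails whenever $r>2n$, and in that range we compute the limit of the worst Kempf index of a smooth variety. We also show that every smooth nondegenerate subvariety of codimension two and degree at least $40$ in $\PP^{r}$, $r\geq 4$, is stable.
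\end{abstract}
\maketitle

\section{Introduction}
Let $S=\CC[x_{0},\ldots,x_{r}]$. Throughout, $X\subset\PP^{r}$ is a smooth irreducible nondegenerate subvariety of dimension $n\geq1$, codimension $c=r-n\geq 1$ and degree $d$. If $P$ is its Hilbert polynomial, then for large $t$ the variety $X$ has a $t$-th Hilbert point in
\[
\textup{Hilb}^{P}(\PP^{r})\hookrightarrow\PP\bigg(\bigwedge^{\binom{r+t}{r}-P(t)}S_{t}\bigg).
\]
When this point is unstable for $\textup{SL}_{r+1}$, it lies in a Hesselink stratum \cite{Hesselink} and has a positive Kempf index $\sigma_{t}(X)$ \cite{Kempf}. Otherwise we put $\sigma_{t}(X)=0$.

\begin{definition}
The \emph{normalized Kempf index} of $X$ is
\[
\tau(X)=\lim_{t\to\infty}\frac{(n+1)\,\sigma_{t}(X)}{tP(t)}.
\]
It is the Kempf index of the Chow form divided by $d$ (Section~\ref{prelim}). Let $s(X)$ be the least degree of a hypersurface containing $X$, and let $\tau_{\max}(n,r,s)$ be the supremum of $\tau(X)$ over all smooth $n$-folds $X\subset\PP^{r}$ with $s(X)\geq s$.
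\end{definition}

In search of the geometric meaning of the Hesselink stratification, C.~Lee \cite{Lee} described the points of largest Kempf index for certain Hilbert polynomials. They represent schemes supported on linear spaces. For hypersurfaces he later related the stratum to the largest multiplicity of a point \cite{Lee2}. Behind such results lies the expectation that instability is caused by singularities. Its model is the following theorem.

\begin{theorem}[{\cite[Proposition 4.2]{GIT}}]
\label{mumford}
Every smooth hypersurface of degree at least $3$ is stable.
\end{theorem}

The proof uses the discriminant and is special to hypersurfaces. In higher codimension a smooth variety can be unstable, as the cubic scroll in $\PP^{4}$ is. Stability or semistability is known for curves embedded by complete linear systems of large degree \cite{Mumford}, for homogeneous varieties \cite{Kempf}, and for high multiples of a polarization with constant scalar curvature and discrete automorphism group \cite{Donaldson}. For a given embedding there are sufficient criteria, due to Sano for complete intersections \cite{Sano}, to Y.~Lee in terms of the log canonical threshold of the Chow form \cite{YLee}, and to Brambila-Paz and Torres-L\'opez for curves \cite{BT}. Benoist \cite{Benoist} explains the difficulties that arise already for smooth complete intersections. We know of no earlier analogue of Theorem~\ref{mumford} for arbitrary smooth varieties with $n,c\geq2$.

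We prove such an analogue and find the exact range in which it holds.
\begin{itemize}
\item If $r\leq 2n$ and $s(X)\geq(r+2)^{(r+1)^{2}}$, then $X$ is Chow stable. The condition on $s(X)$ may be replaced by the inequality
\begin{equation}
\label{criterion}
c_{c-1}(N)\cdot H^{n-c+1}<\frac{c}{n(r+1)}\,d^{2},
\end{equation}
where $N$ is the normal bundle and $H$ is the hyperplane class (Theorem~\ref{main}).
\item If $n\geq2$ and $r\geq 2n+1$, then there are smooth Chow unstable $n$-folds in $\PP^{r}$ with $s(X)$ arbitrarily large. Moreover, for all $n\geq 1$ and $r\geq 2n+1$,
\[
\lim_{s\to\infty}\tau_{\max}(n,r,s)=(r-2n-1)\sqrt{\frac{n}{2(r+1)(r-2n+1)}}
\]
(Theorem~\ref{worst}).
\item If $c=2$, $r\geq4$ and $d\geq 40$, then $X$ is Chow stable (Theorem~\ref{codimtwo}).
\end{itemize}
Nothing is assumed about the canonical class, linear normality or the number of equations. Chow stability implies stability of the $t$-th Hilbert point for $t\gg0$, so the varieties in the first and third statements have quasi-projective moduli (Corollary~\ref{moduli}). The constants have not been optimized. However, large $s(X)$ cannot in general be replaced by large $d$: for $n\geq3$ there are smooth nondegenerate unstable $n$-folds of unbounded degree in $\PP^{2n}$.

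The idea is as follows. If $X$ is disjoint from a variety $Z$ of dimension $c-1$, then the normalized Chow weights of $X$ and $Z$ have nonnegative sum. We take $Z$ \emph{inside} $X$, where hyperplane sections provide cycles of small weight, and push it off $X$ by a vector field. Since $X$ is smooth, the excess intersection formula shows that the resulting loss of weight is governed by $c_{c-1}(N)$. We then show that this loss is $O(1/s(X))$. Reduction to the diagonal of a ruled join is familiar from the arithmetic B\'ezout theorem \cite{BGS}. The Chern classes of $N$ are also the main tool in the boundedness theorems of \cite{EP} and \cite{Schneider}.

\section{Preliminaries on Chow Weights}
\label{prelim}
\subsection{Chow weights and the Kempf index}
Fix coordinates $x_{0},\ldots,x_{r}$ and real weights $u_{0}\leq\cdots\leq u_{r}$. Put $\delta=u_{r}-u_{0}$ and
\[
\Lambda_{k}=\{x_{k+1}=\cdots=x_{r}=0\}\cong\PP^{k},\qquad\Lambda_{-1}=\emptyset .
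\]
We write $\widehat{Y}$ for the affine cone over a subvariety $Y$, and $h_{Y}$ for its Hilbert function.

\begin{definition}
Let $Y$ be an effective cycle of dimension $m$. Its Chow form $R_{Y}(L_{0},\ldots,L_{m})$ is homogeneous of degree $\deg Y$ in the coefficients of each linear form $L_{i}=\sum_{j}a_{ij}x_{j}$. Give $a_{ij}$ the weight $u_{j}$. Define $\mu(Y)=\mu(Y,u)$ to be the largest weight of a monomial of $R_{Y}$, divided by $\deg Y$.
\end{definition}

Chow forms are multiplicative, so $\mu(\sum m_{a}Y_{a})$ is the average of the $\mu(Y_{a})$, weighted by $m_{a}\deg Y_{a}$. Adding $1$ to all $u_{j}$ adds $m+1$ to $\mu(Y)$. By the Hilbert--Mumford criterion, $Y$ is Chow stable if and only if $\mu(Y,u)>0$ for all coordinates and all $u\neq0$ with $\sum u_{j}=0$. It is Chow unstable if and only if $\mu(Y,u)<0$ for some such choice.

For irreducible $Y$, give $x_{j}$ the weight $u_{j}$, and let $\omega_{Y}(t)$ be the largest total weight of a monomial basis of $(S/I_{Y})_{t}$. By \cite[Proposition 2.11]{Mumford} (see also \cite{EF}),
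\begin{equation}
\label{hilbweight}
\omega_{Y}(t)=\deg Y\cdot\mu(Y)\,\frac{t^{m+1}}{(m+1)!}+O(t^{m}).
\end{equation}
The index $\sigma_{t}(X)$ is the positive part of $\sup(-\omega_{X}(t))$, where the supremum is over all coordinates and all $u$ with $\sum u_{j}=0$ and Euclidean norm $\Vert u\Vert=1$. The number $\omega_{X}(t)$ is computed by an initial ideal, and there are only finitely many saturated monomial ideals with Hilbert polynomial $P$. Hence the error in \eqref{hilbweight} is uniform over these choices, and
\begin{equation}
\label{tau}
\tau(X)=\max\{0,\ \sup(-\mu(X,u))\}.
\end{equation}

The second part of the next lemma is an elementary form of one of Zhang's inequalities on successive minima \cite{Zhang}.

\begin{lemma}
\label{basic}
Let $Y$ be irreducible of dimension $m$, and let $k$ be the largest index with $x_{k}|_{Y}\neq0$.
\begin{itemize}
\item[i)] $\mu(Y)\leq u_{k-m}+\cdots+u_{k}$.
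\item[ii)] If $m\geq1$, the intersection cycle $Y'=Y\cdot\{x_{k}=0\}$ satisfies
\[
\mu(Y')\leq\mu(Y)-u_{k}\leq\frac{m}{m+1}\,\mu(Y).
\]
\item[iii)] Let $Z\subset\PP^{r}$ be irreducible, and let $J\subset\PP^{2r+1}$ be the ruled join, with $\widehat{J}=\widehat{Y}\times\widehat{Z}$. If both sets of coordinates have the weights $u$, then $\mu(J)=\mu(Y)+\mu(Z)$.
\end{itemize}
\end{lemma}
\begin{proof}
The polynomial $R_{Y}$ is a form of degree $\deg Y$ in the maximal minors of $(a_{ij})_{j\leq k}$. This gives i). Up to a scalar, $R_{Y'}=R_{Y}(x_{k},L_{1},\ldots,L_{m})$. This gives the first inequality of ii), and the second follows from $\mu(Y)\leq(m+1)u_{k}$. The coordinate ring of $J$ is the tensor product of those of $Y$ and $Z$, so
\[
\omega_{J}(t)=\sum_{a+b=t}\big(\omega_{Y}(a)h_{Z}(b)+h_{Y}(a)\omega_{Z}(b)\big).
\]
Since $\deg J=\deg Y\deg Z$, part iii) follows from \eqref{hilbweight}.
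\end{proof}

We extend the operation $Y\mapsto Y'$ to effective cycles by linearity.

\subsection{Resultants and orders of vanishing}
Let $Y$ be an irreducible projective variety of dimension $m$. Let $E$ be a vector bundle of rank $m+1$ on $Y$, generated by the image of a linear map $V\to H^{0}(E)$ with $\dim V<\infty$. The incidence variety $\{(y,\xi)\in Y\times V\mid\xi(y)=0\}$ is irreducible of dimension $\dim V-1$. Its push-forward to $V$ is the divisor of a homogeneous polynomial $\textup{Res}_{E}$, which is constant or a power of an irreducible polynomial. For $E=\OO(1)^{m+1}$ and $V=S_{1}^{m+1}$, this polynomial is $R_{Y}$.

\begin{lemma}
\label{order}
Let $\xi,\xi'\in V$ with $\xi'\neq0$. Suppose that, over a neighborhood of $0\in\mathbb{A}^{1}$, the zero scheme $Z\subset Y\times\mathbb{A}^{1}$ of $\xi+t\xi'$ lies in $Y\times\{0\}$. Suppose also that $Z$ has pure dimension $k$ and is regularly embedded in $Y\times\mathbb{A}^{1}$, with normal bundle $M$. Then
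\[
\textup{ord}_{t=0}\,\textup{Res}_{E}(\xi+t\xi')=\int_{Z}c_{k}(E|_{Z}/M).
\]
In particular, $\deg\textup{Res}_{E}=\int_{Y}c_{m}(E)$.
\end{lemma}
\begin{proof}
The class of the incidence variety is the localized top Chern class of the tautological section of $E$ on $Y\times V$. The refined Gysin map of the line $t\mapsto\xi+t\xi'$ commutes with proper push-forward and with localized top Chern classes \cite[Theorem 6.2, Proposition 14.1]{Fulton}. So the order at $0$ is the degree of the part of the localized top Chern class of $\xi+t\xi'$ supported on $Z$. The excess intersection formula \cite[Theorem 6.3]{Fulton} gives the stated value. For the last assertion take $\xi=0$ and $\xi'$ without zeros.
\end{proof}

The case $\nu=0$ of the following observation is a standard lower bound for Chow weights; compare \cite{EF}.

\begin{lemma}
\label{loss}
Let $Y$ be an irreducible subvariety of dimension $m$. For $0\leq i\leq m$, let $L_{i}$ be a nonzero linear form involving only coordinates of weight at least $\alpha_{i}$, and let $L_{i}'$ be any linear form. If $R_{Y}(L+tL')$ has order $\nu<\infty$ at $t=0$, then
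\[
\mu(Y)\geq\alpha_{0}+\cdots+\alpha_{m}-\frac{\nu}{\deg Y}\,\delta .
\]
\end{lemma}
\begin{proof}
Some monomial of $R_{Y}$ contributes to the coefficient of $t^{\nu}$. It has $\deg Y$ factors $a_{ij}$ for each $i$, and at most $\nu$ of its factors vanish at $L$. Each of these has weight at least $\alpha_{i}-\delta$, and each of the others has weight at least $\alpha_{i}$.
\end{proof}

\section{An Application of the Excess Intersection Formula}
Let $T\subset\OO_{X}^{r+1}$ be the bundle of rank $n+1$ whose fibre $T_{z}$ is the tangent space of $\widehat{X}$ along $z$. The quotient $Q=\OO_{X}^{r+1}/T$ is $N(-1)$.

\begin{definition}
Put $m=\min(n,c)-1$ and $b=n+m+1=\min(2n,r)$. For an $m$-cycle $Z$ on $X$, define
\[
\nu(Z)=\sum_{i=0}^{m}(m+1-i)\,c_{i}(Q)\cdot H^{m-i}\cdot Z,\qquad\textrm{and put}\qquad\eta(X)=\frac{\nu(H^{n-m})}{d^{2}}.
\]
\end{definition}

If $r\leq2n$, then $\nu(Z)=c_{c-1}(N)\cdot Z$. In this case \eqref{criterion} says that $\eta(X)<\frac{c}{n(r+1)}$.

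\begin{lemma}
\label{key}
Every effective $m$-cycle $Z\neq0$ on $X$ satisfies
\[
\mu(X)+\mu(Z)\geq u_{0}+\cdots+u_{b-1}+u_{r}-\frac{\nu(Z)}{d\deg Z}\,\delta .
\]
\end{lemma}
\begin{proof}
By averaging we may assume that $Z$ is an irreducible subvariety. Let $\Sigma\subset\CC^{r+1}$ be the closure of $\{x-y\mid x\in\widehat{X},\,y\in\widehat{Z}\}$. It is an irreducible cone of dimension at most $b+1$. It contains $\widehat{X}$, and it contains $T_{z}$ for every $z\in Z$. As $X$ is nondegenerate, $\dim(\Sigma\cap\widehat{\Lambda}_{r-1})\leq b$. So a general subspace of $\widehat{\Lambda}_{r-1}$ of dimension $r-b$ meets $\Sigma$ only in $0$. This subspace is the kernel of a map $\pi=(\ell_{0},\ldots,\ell_{b}):\CC^{r+1}\to\CC^{b+1}$ with
\[
\ell_{i}\in x_{i}+\textup{span}\{x_{b},\ldots,x_{r-1}\}\quad(i<b),\qquad\ell_{b}=x_{r}.
\]
If $b=r$, then $\pi$ is the identity.

Since $\pi$ is injective on each $T_{z}$, the quotient $N'=(\OO_{Z}^{b+1}/\pi T)(1)$ is a bundle of rank $m+1$ on $Z$. From $c(N'(-1))=c(T)^{-1}=c(Q)$ we get $\int_{Z}c_{m}(N')=\nu(Z)$. Each linear map $\xi:\CC^{r+1}\to\CC^{b+1}$ defines a section $\bar{\xi}$ of $N'$, and these sections generate $N'$. The rank exceeds $\dim Z$, so we can choose $\xi$ such that $\bar{\xi}$ has no zero.

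Let $J$ be the ruled join of $X$ and $Z$, with coordinates $(x,y)$. It has dimension $b$ and degree $d\deg Z$. Consider the polynomial
\[
\Phi(\xi)=R_{J}\big(\pi(x)-\pi(y)-\xi(y)\big).
\]
We claim that
\begin{equation}
\label{mult}
\textup{ord}_{t=0}\,\Phi(t\xi)=\nu(Z)\quad\textrm{whenever $\bar{\xi}$ has no zero.}
\end{equation}

Embed $Z$ in $J$ as the diagonal $\Delta=\{x=y\}$. Because $X$ is smooth, the projection $[x:y]\mapsto[y]$ from $J$ to $Z$ is a smooth morphism near $\Delta$, and $\Delta$ is a section of it. So $\Delta$ is regularly embedded in $J$, even if $Z$ is singular. Its normal bundle is the relative tangent bundle $T(1)|_{Z}$. The section $\pi(x)-\pi(y)-t\xi(y)$ of $\OO(1)^{b+1}$ on $J\times\mathbb{A}^{1}$ vanishes on $\Delta\times\{0\}$, and its normal derivative there is
\[
(\pi,-\xi):T(1)|_{Z}\oplus\OO_{Z}\longrightarrow\OO_{Z}(1)^{b+1}.
\]
This map is injective on every fibre, with cokernel $N'/\OO_{Z}$. By Nakayama's lemma the zero scheme equals $\Delta\times\{0\}$ in a neighborhood of $\Delta\times\{0\}$. There are no other zeros with $t=0$, since $\ker\pi\cap\Sigma=0$. As $J$ is proper, Lemma~\ref{order} applies. It gives the order $\int_{Z}c_{m}(N'/\OO_{Z})=\nu(Z)$, which proves \eqref{mult}.

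Now apply Lemma~\ref{loss} to $J$ and the forms $\ell_{i}(x)-\ell_{i}(y)$, and use Lemma~\ref{basic} iii).
\end{proof}

\begin{theorem}
\label{weight}
\leavevmode
\begin{itemize}
\item[i)] If $r\leq2n$ and $\sum u_{j}=0$, then
\[
\mu(X)\geq\frac{n}{r}\left(\frac{c}{n(r+1)}-\eta(X)\right)\delta .
\]
\item[ii)] If $r\geq2n+1$, then
\[
\mu(X)\geq\frac{u_{0}+\cdots+u_{2n-1}}{2}+u_{r}-\frac{\eta(X)}{2}\,\delta .
\]
\end{itemize}
\end{theorem}
\begin{proof}
Let $Z$ be the cycle obtained from $X$ by applying $Y\mapsto Y'$ exactly $n-m$ times. Its class on $X$ is $H^{n-m}$, so $\deg Z=d$ and $\nu(Z)=\eta(X)d^{2}$. The first cut is made by $x_{r}$, because $X$ is nondegenerate. Lemma~\ref{basic} ii) gives $\mu(X')\leq\mu(X)-u_{r}$, and then
\[
\mu(Z)\leq\frac{m+1}{n}\,\big(\mu(X)-u_{r}\big).
\]
We substitute this in Lemma~\ref{key}. If $r\geq2n+1$, then $m+1=n$ and $b=2n$, and we obtain ii). If $r\leq2n$, then $m+1=c$ and $b=r$, and we obtain
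\[
\frac{r}{n}\,\mu(X)\geq\frac{c}{n}\,u_{r}-\eta(X)\,\delta .
\]
Part i) follows because $(r+1)u_{r}=\sum_{j}(u_{r}-u_{j})\geq\delta$.
\end{proof}

\section{Stability of Smooth Varieties of Small Codimension}
We now bound $\eta(X)$ in terms of $s(X)$, by comparing $X$ with a complete intersection of comparable degree.

\begin{lemma}
\label{growth}
Let $A=2^{r}(r+1)!$, and let $Y\subset\PP^{r}$ be irreducible of dimension at least $k$. Then $h_{Y}(t')\geq A^{-1}(t'/t)^{k}\,h_{Y}(t)$ for all integers $t'\geq t\geq1$.
\end{lemma}
\begin{proof}
The forms of degree $t$ embed $Y$ as a nondegenerate variety $Y_{0}\subset\PP^{M}$, where $M+1=h_{Y}(t)$. Let $Y_{j}$ be its section by $j$ general hyperplanes. Then $Y_{k}$ spans $\PP^{M-k}$, so $h_{Y_{k}}(\lambda)\geq M-k+1$ for $\lambda\geq1$. Summing the inequalities $h_{Y_{j}}(\lambda)-h_{Y_{j}}(\lambda-1)\geq h_{Y_{j+1}}(\lambda)$, we get
\[
h_{Y}(\lambda t)=h_{Y_{0}}(\lambda)\geq(M-k+1)\binom{\lambda+k-1}{k}\geq\frac{M+1}{k+1}\cdot\frac{\lambda^{k}}{k!}.
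\]
Take $\lambda=\lfloor t'/t\rfloor\geq t'/2t$.
\end{proof}

Up to the constant, the next lemma is due to Chardin and Philippon \cite{CP}; see also \cite{Walsh}. We include a proof.

\begin{lemma}
\label{ci}
There are forms $f_{1},\ldots,f_{c}$ of degrees $d_{j}\geq s(X)$ such that $X$ is an irreducible component of their zero set and
\[
d_{1}\cdots d_{c}\leq(r+2)^{c(r+1)}\,d .
\]
\end{lemma}
\begin{proof}
For $1\leq j\leq c$, let $t_{j}$ be the largest integer such that the zero set of $(I_{X})_{t_{j}}$ has an irreducible component $Y_{j}\supset X$ of codimension less than $j$. Then $1\leq s(X)-1=t_{1}\leq\cdots\leq t_{c}$. Put $t_{0}=1$ and $d_{j}=t_{j}+1$. Choose general forms $f_{j}\in(I_{X})_{d_{j}}$ in succession. By induction and the maximality of $t_{j}$, each component of $\{f_{1}=\cdots=f_{j}=0\}$ containing $X$ has codimension $j$. For $j=c$ this says that $X$ is a component.

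We have $h_{X}(t)=h_{Y_{j}}(t)$ for $t\leq t_{j}$. So Lemma~\ref{growth} gives
\[
h_{X}(t_{j})\geq A^{-1}(t_{j}/t_{j-1})^{r-j+1}\,h_{X}(t_{j-1}).
\]
Multiplying these inequalities, we find $h_{X}(t_{c})\geq A^{-c}(r+1)\,t_{1}\cdots t_{c}\cdot t_{c}^{n}$. On the other hand, the degree of a nondegenerate variety exceeds its codimension. For the $t_{c}$-th Veronese image of $X$ this reads $h_{X}(t_{c})\leq dt_{c}^{n}+n\leq(r+1)dt_{c}^{n}$. Hence $t_{1}\cdots t_{c}\leq A^{c}d$. Finally $d_{j}\leq2t_{j}$, and $2A\leq(r+2)^{r+1}$ by the inequality of arithmetic and geometric means.
\end{proof}

\begin{lemma}
\label{eta}
We have $\eta(X)\leq c\,2^{c-1}(r+2)^{2c(r+1)}/s(X)$.
\end{lemma}
\begin{proof}
Take the $f_{j}$ of Lemma~\ref{ci} and general forms $g_{j}$ of the same degrees. For small $t\neq0$, the equations $f_{j}+tg_{j}=0$ define a smooth complete intersection $X_{t}$. Let $\Gamma_{t}\subset\PP^{r}\times\textup{Gr}(\CC^{r+1},n+1)$ be the graph of its Gauss map. We claim that the limit cycle $\Gamma_{0}$ contains the graph $\Gamma$ of the Gauss map of $X$.

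Let $\mathcal{Y}\subset\PP^{r}\times\mathbb{A}^{1}$ be a component of the total space containing $X\times\{0\}$. Its dimension is at least $n+1$, and $X$ is a component of the fibre over $0$. So $\mathcal{Y}$ dominates $\mathbb{A}^{1}$ and has dimension $n+1$. On its normalization choose a prime divisor $D$ lying over $X$. At a general point of $D$ the map $D\to X$ is \'etale, and there are analytic coordinates $z_{1},\ldots,z_{n},\zeta$ with $D=\{\zeta=0\}$ and $t=\zeta^{e}$ for some $e\geq1$. Near this point the slices $\zeta=\textup{const}$ are immersed in $\PP^{r}$ as open subsets of the $X_{t}$, and their tangent spaces converge to those of $X$. This proves the claim.

The class $c_{i}(Q)H^{n-i}$ is nonnegative on effective $n$-cycles of $\PP^{r}\times\textup{Gr}(\CC^{r+1},n+1)$, because the universal quotient $Q$ is globally generated. So its degree on $\Gamma$ is at most its degree on $\Gamma_{t}$. On $X_{t}$ we have $Q=\bigoplus_{j}\OO(d_{j}-1)$. Thus, for $i<c$,
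\[
\int_{X}c_{i}(Q)H^{n-i}\leq d_{1}\cdots d_{c}\sum_{|I|=i}\ \prod_{j\in I}d_{j}\leq\binom{c}{i}\frac{(d_{1}\cdots d_{c})^{2}}{s(X)}.
\]
The lemma follows from $m+1\leq c$ and $\sum_{i}(c-i)\binom{c}{i}=c\,2^{c-1}$.
\end{proof}

\begin{theorem}
\label{main}
Let $X\subset\PP^{r}$ be a smooth irreducible nondegenerate $n$-fold with $n<r\leq2n$. If \eqref{criterion} holds, then $X$ is Chow stable. In particular, $X$ is Chow stable if it lies on no hypersurface of degree less than $(r+2)^{(r+1)^{2}}$.
\end{theorem}
\begin{proof}
The first statement follows from Theorem~\ref{weight} i) and the Hilbert--Mumford criterion. Since $2c\leq r$, we have
\[
n(r+1)\,2^{c-1}(r+2)^{2c(r+1)}<(r+2)^{2+(r-1)+r(r+1)}=(r+2)^{(r+1)^{2}}.
\]
So the hypothesis of the second statement implies \eqref{criterion}, by Lemma~\ref{eta}.
\end{proof}

\begin{example}
In practice \eqref{criterion} holds long before this bound on $s(X)$ is reached. Let $r\leq2n$. A complete intersection has $\eta=\sum_{j}1/d_{j}$. If $X$ is arbitrary and $f:\PP^{r}\to\PP^{r}$ is given by general forms of degree $k$, then $f^{-1}(X)$ is smooth with normal bundle $f^{*}N$, and $\eta(f^{-1}(X))=\eta(X)/k$.
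\end{example}

\section{Worst Unstable Smooth Varieties of Large Codimension}
All our unstable varieties lie on cones over curves. Write $r+1=a+l$ and $\Lambda=\Lambda_{a-1}$. Let $C\subset\PP^{l-1}$ be a smooth irreducible nondegenerate curve of degree $k$ in the space of the last $l$ coordinates. The $\PP^{a}$-bundle
\[
G=\{(z,y)\in C\times\PP^{r}\mid y\in\langle\Lambda,z\rangle\}=\PP\big(\OO_{C}^{a}\oplus\OO_{C}(1)\big)
\]
has a projection $\phi:G\to\PP^{r}$. The scheme $\phi^{-1}(\Lambda)$ is the divisor $E=C\times\Lambda$, and $\phi$ is a closed immersion over $\PP^{r}\setminus\Lambda$. We have $E\sim H-F$, where $F$ is the pull-back of $\OO_{C}(1)$.

Let $B$ be a very ample divisor of degree $\beta$ on $C$, and let $e_{1},\ldots,e_{a+1-n}$ be positive integers. The divisors $e_{i}H+B$ are very ample on $G$. In this section, let $Y\subset G$ be the intersection of general members of these systems. It is a smooth irreducible $n$-fold, and
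\begin{equation}
\label{degrees}
H^{n}\cdot Y=\Big(k+\beta\sum_{i}e_{i}^{-1}\Big)\prod_{i}e_{i},\qquad F\cdot H^{n-1}\cdot Y=k\prod_{i}e_{i}.
\end{equation}
Let $\chi$ be the weight vector which is $0$ on the first $a$ coordinates and $1$ on the last $l$.

\begin{lemma}
\label{cone}
Suppose that $a=2n$, or that $a=2n-2\geq 2$, $C\cong\PP^{1}$ and $\beta=1$. Then $\phi$ embeds $Y$ as a nondegenerate subvariety of $\PP^{r}$, and
\[
s(Y)\geq\min\{s(C),e_{1},\ldots,e_{a+1-n}\},\qquad\mu(Y,\chi)\leq1+\frac{k}{k+\beta\sum_{i}e_{i}^{-1}} .
\]
\end{lemma}
\begin{proof}
For the embedding it suffices to show that $Y$ meets each curve $C\times\{y\}\subset E$ in length at most one. The equations of $Y$ restrict on $E$ to general elements of $H^{0}(B)\otimes H^{0}(\OO_{\Lambda}(e_{i}))$. If $a=2n$, the subschemes of length two in these curves form a family of dimension $2n+1$. Each imposes $2n+2$ conditions on the $n+1$ equations, so none lies on $Y$. In the other case the $n-1$ equations are linear on $C\cong\PP^{1}$. Their $2n-2$ coefficients are general forms on $\Lambda\cong\PP^{2n-3}$, so they have no common zero.

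By the computation in \eqref{degrees}, the $H$-degree strictly increases each time we impose one of the equations. So a linear form which is nonzero on one partial intersection is nonzero on the next, and $Y$ is nondegenerate. A general fibre of $Y\to C$ is a reduced complete intersection of degrees $e_{i}$ in $\PP^{a}$. Hence a form of degree less than every $e_{i}$ which vanishes on $Y$ vanishes on $\phi(G)$. Its coefficients with respect to the first $a$ variables then vanish on $C$. This gives the bound on $s(Y)$.

A monomial of degree $t$ and weight at least $j$ gives a section of $tH-jE$. Therefore
\[
\omega_{Y}(t)\leq\sum_{j=0}^{t}h^{0}\big(Y,(t-j)H+jF\big)=h^{0}\big(Y,\textup{Sym}^{t}(\OO(H)\oplus\OO(F))\big).
\]
Both $H$ and $F$ are nef and $F^{2}=0$. By asymptotic Riemann--Roch, the right side is $(H^{n}+FH^{n-1})\cdot Y\ t^{n+1}/(n+1)!+O(t^{n})$. Now use \eqref{hilbweight} and \eqref{degrees}.
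\end{proof}

\begin{theorem}
\label{worst}
Let $r\geq2n+1$. Then
\[
\lim_{s\to\infty}\tau_{\max}(n,r,s)=(r-2n-1)\sqrt{\frac{n}{2(r+1)(r-2n+1)}} .
\]
If $(n,r)\neq(1,3)$, there are smooth Chow unstable $n$-folds $X\subset\PP^{r}$ with $s(X)$ arbitrarily large.
\end{theorem}
\begin{proof}
Call the right side $\tau_{0}$, and put $l=r+1-2n\geq2$. Let $q\in\mathbb{R}^{r+1}$ have its first $2n$ entries equal to $1/2$ and its last $l$ entries equal to $1/l$. The orthogonal projection of $q$ to the hyperplane $\sum u_{j}=0$ has norm
\[
\left(\frac12-\frac1l\right)\sqrt{\frac{2nl}{r+1}}=\tau_{0}.
\]
Let $u$ be a unit vector in this hyperplane, with nondecreasing entries. Then $\delta\leq\sqrt2$, and $u_{r}$ is at least the mean of the last $l$ entries. Theorem~\ref{weight} ii) gives
\[
\mu(X)\geq\langle q,u\rangle-\eta(X)/\sqrt2\geq-\tau_{0}-\eta(X)/\sqrt2 .
\]
By \eqref{tau} and Lemma~\ref{eta}, $\tau_{\max}(n,r,s)\leq\tau_{0}+O(1/s)$. If $r=2n+1$, then $\tau_{0}=0$ and the formula follows.

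Let $r\geq2n+2$, so that $l\geq3$. Given $s\geq2$, apply Lemma~\ref{cone} with $a=2n$, all $e_{i}=s$, and $C$ a smooth complete intersection of hypersurfaces of degree $s$. Then $s(Y)\geq s$, and the bound on $\mu(Y,\chi)$ tends to $1$ as $\beta\to\infty$. We subtract from $\chi$ its mean $l/(r+1)$ and normalize. This gives
\[
\tau_{\max}(n,r,s)\geq\left(\frac{(n+1)l}{r+1}-1\right)\sqrt{\frac{r+1}{2nl}}=\frac{n(l-2)}{\sqrt{2nl(r+1)}}=\tau_{0}>0 .
\]

It remains to find unstable varieties when $r=2n+1$ and $n\geq2$. We now apply Lemma~\ref{cone} with $a=2n-2$, $l=4$, $\beta=1$, all $e_{i}=s$, and $C\subset\PP^{3}$ a general rational curve of degree $k\geq\binom{s+3}{3}$. This curve is smooth. It lies on no surface of degree $s$, because a map of degree $k$ from $\PP^{1}$ can be prescribed at $k+1$ points. Thus $s(Y)\geq s$ and $\mu(Y,\chi)<2=(n+1)l/(r+1)$, so $Y$ is Chow unstable.
\end{proof}

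\begin{example}
Let $r=2n$ and $n\geq3$. In Lemma~\ref{cone} take $a=2n-2$, $l=3$, $C$ a conic, $\beta=1$ and $(e_{i})=(1,\ldots,1,e)$. Then $Y\subset\PP^{2n}$ is smooth and nondegenerate of degree $ne+1$, and
\[
\mu(Y,\chi)<1+\frac2n<\frac{3(n+1)}{2n+1}.
\]
So $Y$ is Chow unstable for every $e$. These varieties lie on a quadric. They show that a lower bound on the degree would not suffice in Theorem~\ref{main}.
\end{example}

\section{Stability of Smooth Varieties of Codimension Two}
In this section $c=2$ and $r\geq4$, so that $m=1$ and $b=r$. Assume that $u\neq0$ and $\sum u_{j}=0$. It is convenient to put
\[
w_{j}=-u_{j},\qquad\gamma_{j}=w_{j-1}-w_{j}\geq0,\qquad\epsilon=\frac1d,\qquad\theta=\frac12+\epsilon .
\]
Then $\delta=\sum_{j}\gamma_{j}>0$ and $-w_{r}=\frac{1}{r+1}\sum_{j}j\gamma_{j}$. For an effective $1$-cycle $Z\neq0$ on $X$, define
\[
\theta(Z)=\frac{c_{1}(N)\cdot Z-\deg Z}{d\deg Z}.
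\]
This is positive because $N(-1)$ is globally generated. By Castelnuovo's bound, a general curve section of $X$ has genus $g\leq(d-2)^{2}/4$. Hence
\begin{equation}
\label{castelnuovo}
c_{1}(N)\cdot H^{n-1}=2g-2+4d\leq\frac{d^{2}}{2}+2d,\qquad\textrm{that is,}\qquad\theta(H^{n-1})\leq\theta .
\end{equation}
Here $\eta(X)$ need not be small, so we refine Lemma~\ref{key} by choosing the vector field with care.

\begin{lemma}
\label{refined}
Let $Z\subset X$ be an irreducible curve, and let $i,i',p,p'$ be indices with the following properties.
\begin{itemize}
\item $x_{i}|_{Z}\neq0$ and $Z\cap\Lambda_{i'-1}=\emptyset$.
\item Some $v\in\widehat{\Lambda}_{p}$ lies in none of the spaces $T_{z}$, $z\in Z$.
\item $\widehat{\Lambda}_{p'}+T_{z}=\CC^{r+1}$ for all $z\in Z$.
\end{itemize}
Then
\[
\mu(X)+\mu(Z)\geq-\theta(Z)(w_{i}-w_{p})-\epsilon(w_{i'}-w_{p'}).
\]
In particular, whenever $x_{i}|_{Z}\neq0$,
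\begin{equation}
\label{simple}
\mu(X)+\mu(Z)\geq-\theta(Z)(w_{i}-w_{r})-\epsilon\delta .
\end{equation}
\end{lemma}
\begin{proof}
We use the proof of Lemma~\ref{key}, where now $\pi$ is the identity and $N'=N|_{Z}$. Put $\nu=c_{1}(N)\cdot Z$ and $e=\deg Z$. By \eqref{mult}, the lowest homogeneous part $\Phi_{\nu}$ of $\Phi$ has degree $\nu$, and it vanishes only where $\textup{Res}_{N|_{Z}}$ does. The latter is a power of an irreducible polynomial and also has degree $\nu$. So the two agree up to a scalar.

Choose general $v'\in\widehat{\Lambda}_{p'}$ and $\ell\in\textup{span}\{x_{i'},\ldots,x_{r}\}$, and put $\xi=x_{i}v$ and $\xi'=\ell v'$. At each of the finitely many points of $Z\cap\{x_{i}=0\}$, the form $\ell$ is nonzero and $v,v'$ give a basis of $Q$. So the zero scheme of $\bar{\xi}+t\bar{\xi}'$ near $t=0$ is $\{x_{i}=t=0\}$, a complete intersection of length $e$. By Lemma~\ref{order}, $\Phi_{\nu}(\xi+t\xi')$ has order $e$. Hence $\Phi$ has a monomial of degree $\nu$ in which $\nu-e$ factors are matrix entries that are nonzero for $\xi$, and the other $e$ are nonzero for $\xi'$.

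A monomial $\prod\xi_{jk}$ of $\Phi$ comes from a monomial of $R_{J}$ of weight
\[
de\,(u_{0}+\cdots+u_{r})+\sum(u_{k}-u_{j})=\sum(w_{j}-w_{k}),
\]
where the sums run over the factors. The nonzero entries of $\xi$ have $j\leq p$ and $k=i$, and those of $\xi'$ have $j\leq p'$ and $k\geq i'$. Thus
\[
de\,\mu(J)\geq(\nu-e)(w_{p}-w_{i})+e(w_{p'}-w_{i'}),
\]
which is the first inequality. The choice $i'=0$, $p=p'=r$ is always allowed, because $\bigcup_{z\in Z}T_{z}$ has dimension at most $r$. It gives \eqref{simple}.
\end{proof}

We shall use two classical theorems. By Zak's theorem on tangencies \cite[Chapter I]{Zak}, a hyperplane is tangent to $X$ along a set of dimension at most $c-1=1$. By Barth's theorem \cite{Barth}, $H^{2}(X,\mathbb{Q})=\mathbb{Q}H$ if $r\geq6$. In that case \eqref{castelnuovo} gives $\theta(Z)\leq\theta$ for every curve $Z\subset X$.

\begin{definition}
Put $K=\lfloor r/2\rfloor+1$, and $g_{k}=w_{k}-w_{\min(r,\,r-k+2)}$ for $0\leq k\leq K$. Then $\delta=g_{0}\geq g_{1}\geq\cdots\geq g_{K}\geq0$.
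\end{definition}

\begin{lemma}
\label{family}
If $r\geq6$, then
\begin{align}
\mu(X)&\geq w_{0}+w_{r-1}-\epsilon g_{0},\label{first}\\
\mu(X)&\geq w_{k-1}+w_{r-k+2}+(1-\theta)g_{k}-\epsilon g_{k-2}\qquad(2\leq k\leq K).\label{second}
\end{align}
\end{lemma}
\begin{proof}
The set $X\cap\Lambda_{r-1}$ has codimension two in $\Lambda_{r-1}$. So a general line in $\Lambda_{r-1}$ through the point $\Lambda_{0}$ meets $X$ at most in that point, and is not tangent to $X$ there. The line is defined by the $n+1$ forms $x_{j}-a_{j}x_{r-1}$ $(1\leq j\leq r-2)$ and $x_{r}$; call them $L$. For general $L'$, the zero scheme of $L+tL'$ on $X\times\mathbb{A}^{1}$ near $t=0$ is empty or a reduced point. So $R_{X}(L+tL')$ has order at most one by Lemma~\ref{order}, and Lemma~\ref{loss} gives \eqref{first}.

Now let $2\leq k\leq K$, and put $p=r-k+2\geq k$ and $p'=\min(r,p+1)$. Suppose first that $\dim X\cap\Lambda_{k}\leq k-2$. Then a general line in $\Lambda_{k}$ misses $X$. It is defined by the $x_{j}$ with $j>k$ and by forms in $x_{j}+\textup{span}\{x_{k-1},x_{k}\}$ with $j\leq k-2$. Lemma~\ref{loss} gives $\mu(X)\geq w_{k-1}+w_{k}=w_{k-1}+w_{p}+g_{k}$, which implies \eqref{second}.

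Otherwise choose an irreducible $W\subset X\cap\Lambda_{k}$ of dimension $k-1$. By Zak's theorem, the pairs $(z,h)$ such that $h\supset\Lambda_{p}$ is a hyperplane tangent to $X$ at $z$ form a set of dimension at most $r-p=k-2$. So the map $\widehat{\Lambda}_{p}\to Q_{z}$ has rank at most one on a set of dimension at most $k-2$, and rank zero on a set of dimension at most $k-3$. On the locus in $W$ where the rank is $j$, the section of $Q$ given by a general $v\in\widehat{\Lambda}_{p}$ vanishes in codimension at least $j$. Hence its zero set on $W$ has dimension at most $k-3$. Likewise the set where $\widehat{\Lambda}_{p'}\to Q_{z}$ is not surjective has dimension at most $k-3$.

A general plane in $\Lambda_{k}$ misses these two sets and $\Lambda_{k-3}$. Let $Z$ be a component of its intersection with $W$, and let $i\leq k$ be the largest index with $x_{i}|_{Z}\neq0$. Lemma~\ref{refined} applies with $i'=k-2$. Using Lemma~\ref{basic} i), $\theta(Z)\leq\theta\leq1$ and $w_{k-2}-w_{p'}\leq g_{k-2}$, we get
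\begin{align*}
\mu(X)&\geq w_{i-1}+w_{i}-\theta(w_{i}-w_{p})-\epsilon g_{k-2}\\
&\geq w_{k-1}+(1-\theta)w_{k}+\theta w_{p}-\epsilon g_{k-2}.
\end{align*}
This is \eqref{second}.
\end{proof}

\begin{theorem}
\label{codimtwo}
Let $r\geq4$. Every smooth nondegenerate subvariety of $\PP^{r}$ of codimension two and degree $d\geq40$ is Chow stable. If $r=4$, it suffices that $d\geq21$.
\end{theorem}
\begin{proof}
We must show that $\mu(X)>0$.

\emph{The case $r=4$.} Let $Z=X'$, so that $\mu(Z)\leq\mu(X)+w_{4}$. Inequality \eqref{simple} holds with some $i\geq2$ for every component of $Z$ other than the line $L=\Lambda_{1}$. Suppose that $L$ occurs in $Z$, with multiplicity $a\leq d$. The divisor $H-L$ on $X$ is base point free and $H-aL$ is effective, so
\[
0\leq(H-L)(H-aL)=d-a-1+aL^{2}.
\]
Adjunction gives $c_{1}(N)\cdot L=3-L^{2}$. Hence $a\theta(L)=a(2-L^{2})/d\leq2$. Averaging \eqref{simple} over the components of $Z$ and using \eqref{castelnuovo}, we obtain
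\begin{align*}
2\mu(X)&\geq-w_{4}-2\epsilon\gamma_{2}-\theta(\gamma_{3}+\gamma_{4})-\epsilon\delta\\
&=\left(\tfrac15-\epsilon\right)\gamma_{1}+\left(\tfrac25-3\epsilon\right)\gamma_{2}+\left(\tfrac1{10}-2\epsilon\right)\gamma_{3}+\left(\tfrac3{10}-2\epsilon\right)\gamma_{4}.
\end{align*}
This is positive for $d\geq21$.

\emph{The case $r=5$.} By Zak's theorem, all components of the surface $X'=X\cdot\Lambda_{4}$ have multiplicity one. Let $e$ be the total degree of those contained in $\Lambda_{3}$. On a general hyperplane section of $X$ they cut out a plane curve $C$ of degree $e$, and $H-C$ is effective there. The Hodge index theorem gives $C^{2}\leq e^{2}/d\leq e$. By adjunction, the nefness of $c_{1}(N)$ and \eqref{castelnuovo},
\[
e^{2}\leq e^{2}+2e-C^{2}=c_{1}(N)\cdot C\leq\frac{d^{2}}{2}+2d .
\]
For $d\geq40$ this gives $e/d<3/4$.

Let $Z=X''$. The components of $X'$ outside $\Lambda_{3}$ are cut by $x_{4}$. The others are cut by $x_{3}$, except that the plane $\Lambda_{2}$, if it occurs, is cut by $x_{2}$. So Lemma~\ref{basic} ii) gives
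\[
\mu(Z)\leq\mu(X)+w_{5}+w_{4}+\tfrac34\gamma_{4}+\epsilon\gamma_{3}.
\]
Averaging \eqref{simple}, which holds with some $i\geq1$ on every component of $Z$, gives $\mu(X)+\mu(Z)\geq-\theta(w_{1}-w_{5})-\epsilon\delta$. Since $-w_{4}-w_{5}=\frac13(\gamma_{1}+2\gamma_{2}+3\gamma_{3}+4\gamma_{4}+2\gamma_{5})$, we obtain
\[
2\mu(X)\geq\left(\tfrac13-\epsilon\right)\gamma_{1}+\left(\tfrac16-2\epsilon\right)(\gamma_{2}+\gamma_{5})+\left(\tfrac12-3\epsilon\right)\gamma_{3}+\left(\tfrac1{12}-2\epsilon\right)\gamma_{4}>0 .
\]

\emph{The case $r\geq6$.} Suppose that $\mu(X)\leq0$. Multiplying \eqref{second} by $3/2$ and rearranging, we get
\begin{equation}
\label{third}
0\geq w_{k-1}+w_{k}+w_{r-k+2}+\tfrac12\gamma_{k}+\left(\tfrac14-\tfrac32\epsilon\right)g_{k}-\tfrac32\epsilon g_{k-2}.
\end{equation}
We add the following inequalities:
\begin{itemize}
\item \eqref{first}, and \eqref{third} for $k=2$;
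\item \eqref{second} for $4\leq k<K$;
\item \eqref{second} for $k=K$ if $r$ is even, and \eqref{third} for $k=K$ if $r$ is odd.
\end{itemize}
Each of the terms $w_{0},\ldots,w_{r}$ occurs exactly once, so these terms add up to zero. For $k\geq4$ the total coefficient of $g_{k}$ is at least $\frac14-3\epsilon>0$. The negative terms coming from $k=4$ and $k=5$ add up to at least $-\frac52\epsilon g_{2}$. Since $g_{1}=\gamma_{2}+g_{2}$, we find
\[
0\geq\tfrac12\gamma_{2}+\left(\tfrac14-4\epsilon\right)g_{2}-\tfrac52\epsilon\delta\geq\left(\tfrac14-4\epsilon\right)g_{1}-\tfrac52\epsilon\delta .
\]
For $\epsilon\leq1/40$ this gives $w_{1}-w_{r}=g_{1}\leq\frac5{12}\delta$. Therefore
\[
-w_{r}=\frac1{r+1}\sum_{j}(w_{j}-w_{r})\leq\frac{\delta+(r-1)g_{1}}{r+1}\leq\frac{5r+7}{12(r+1)}\,\delta\leq\frac{37}{84}\,\delta .
\]
Now \eqref{first} gives $\mu(X)\geq(1-\epsilon)\delta+2w_{r}\geq\left(\frac{39}{40}-\frac{37}{42}\right)\delta>0$, a contradiction.
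\end{proof}

\begin{corollary}
\label{moduli}
Let $U\subset\textup{Hilb}^{P}(\PP^{r})$ be the open subscheme of varieties satisfying the hypotheses of Theorem~\ref{main} or of Theorem~\ref{codimtwo}. For $t\gg0$, all points of $U$ are stable with respect to the $t$-th Pl\"ucker embedding. Hence they have finite stabilizers in $\textup{PGL}_{r+1}$, and $U$ has a quasi-projective geometric quotient.
\end{corollary}
\begin{proof}
Chow stable points of a Hilbert scheme are Hilbert stable for $t\gg0$ \cite{Fogarty}; this also follows from the uniformity in \eqref{hilbweight}. An invariant open subset of the stable locus has a quasi-projective geometric quotient \cite[Theorem 1.10]{GIT}.
\end{proof}

We have not classified the unstable smooth varieties of codimension two and degree less than $40$. For $c\geq3$ and $r\leq2n-1$, we do not know whether large degree alone implies stability. By Theorem~\ref{main}, any counterexamples lie on hypersurfaces of bounded degree.

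\end{document}
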